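# The Casimir–Polder law in non-relativistic quantum electrodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the interaction energy of neutral atoms coupled to the quantized radiation field decays like $R^{-7}$. The coefficient is the one predicted by Casimir and Polder, with the magnetic terms of Feinberg and Sucher. We treat the full Pauli–Fierz Hamiltonian at arbitrary coupling, without dipole approximation or infrared cutoff. The hypotheses are the QED versions of those used by Anapolitanos and Sigal for London's $R^{-6}$ law. We verify them for the system studied by Casimir and Polder, two hydrogen atoms, at the physical value of the fine-structure constant.

## 1. Introduction and results

### Previous work

For atoms with instantaneous Coulomb interactions, London's $R^{-6}$ law is a theorem. Morgan and Simon [MoS] established asymptotic expansions, and Lieb and Thirring [LT] proved a universal upper bound. Anapolitanos and Sigal [AS] obtained the exact leading term for any collection of atoms, under a neutrality condition (E) and a non-degeneracy condition (D). Refinements appear in [An, BHHV].

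London's law is not expected to be the true long-range law. Casimir and Polder [CP] argued in 1948, by fourth-order perturbation theory, that the radiation field cancels the $R^{-6}$ term and leaves an $R^{-7}$ attraction. Feinberg and Sucher [FS] predicted the magnetic contributions. The best mathematical results on this problem are the following.

* Miyao and Spohn [MS1, MS2] analysed the second cumulant of a path integral, assuming that the higher cumulants are negligible. The magnetic coefficients in [MS1] differ from those in [FS].
* Koppen [K] treated the fourth-order coefficient of the perturbation series in the dipole approximation.
* Miyao [Mi] proved an $R^{-7}$ law for an exactly solvable model of harmonically bound electrons in the dipole approximation.
* Olivieri [O] treated an atom near a wall, in the dipole approximation with at most one photon, over a bounded range of distances.

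Both [Mi] and [O] state the problem for the full Hamiltonian as open. To our knowledge, even the cancellation of the $R^{-6}$ term had not been proved at any nonzero coupling.

### The model

We use Heaviside–Lorentz units in which $\hbar$, the speed of light and the electron mass equal $1$. The electron charge is $q\ne0$, and $\alpha_{\rm f}=q^2/4\pi$. Nuclei with atomic numbers $Z_1,\dots,Z_M$ are fixed at $y_1,\dots,y_M$. There are $N=\sum Z_j$ electrons, and $R=\min_{j\ne j'}|y_j-y_{j'}|$.

Let $\mathcal F$ be the bosonic Fock space over $\mathfrak h=L^2(\mathbb R^3;\mathbb C^3)$. Put $\phi(f)=a(f)+a^*(f)$ and $H_{\rm f}=d\Gamma(|k|)$. The ultraviolet cutoff $\kappa$ is smooth, real and radial, equals $1$ near $0$, and is supported in $|k|\le\Lambda$. With $\hat k=k/|k|$ and $P_k=1-\hat k\otimes\hat k$, define
$$
G_x(k)=\frac{\kappa(k)\,e^{-ik\cdot x}}{(2\pi)^{3/2}\sqrt{2|k|}}\,P_k,\qquad A_\nu(x)=\phi(G_xe_\nu),\qquad B=\operatorname{curl}A .
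$$
The longitudinal modes are uncoupled. They are included, as in [LL2], to avoid polarization vectors. The Hamiltonian on $\bigwedge^NL^2(\mathbb R^3;\mathbb C^2)\otimes\mathcal F$ is
$$
H(y)=\sum_{i=1}^N\Big(\tfrac12\pi_i^2-\tfrac{gq}{2}\,s_i\cdot B(x_i)\Big)+V+H_{\rm f},\qquad \pi_i=p_i-qA(x_i). \tag{1.1}
$$
Here $s_i$ is the spin, $g\in\mathbb R$, and $V$ is the Coulomb energy of all electrons and nuclei. We write $\inf K$ for the bottom of the spectrum of an operator $K$, and $\bar K=K-\inf K$. Put $E(y)=\inf H(y)$.

Let $E_j(n)$ be the lowest energy of (1.1) for $n$ electrons and the single nucleus $Z_j$. Let $E_0(n)$ be the same with no nucleus. Let $H_j$ be the Hamiltonian of the neutral atom $j$, placed at the origin, and put $E_j=E_j(Z_j)$. By [GLL, LL1], $H_j$ has a ground state for all $q,g,\Lambda$. We use two conditions.

**(E)** $\ \sum_{j=1}^ME_j<\sum_{j=0}^ME_j(n_j)$ whenever $\sum_{j=0}^M n_j=N$ and $(n_0,\dots,n_M)\ne(0,Z_1,\dots,Z_M)$.

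**(D)** For each $j$, either the ground state of $H_j$ is non-degenerate, or $g=0$ and the ground states form a single spin multiplet.

For one atom, define the electric and magnetic moments
$$
d=q\sum_ix_i,\qquad \mu=\frac q2\sum_i(x_i\times\pi_i+gs_i).
$$
If $\Psi$ is a normalized ground state of $H_j$, the static electric and magnetic polarizabilities are
$$
\alpha_j=2\langle d_3\Psi,\bar H_j^{-1}d_3\Psi\rangle,\qquad
\beta_j=2\langle \mu_3\Psi,\bar H_j^{-1}\mu_3\Psi\rangle-\frac{q^2}{6}\sum_i\big\||x_i|\Psi\big\|^2 . \tag{1.2}
$$
Under (D) they do not depend on the choice of $\Psi$. Since $\bar H_j$ has no spectral gap, their finiteness has to be proved.

### Results

**Theorem 1.** *Let $q\neq0$, $g$ and $\kappa$ be arbitrary, and assume (E) and (D). Then $\alpha_j$ and $\beta_j$ are finite. For every $\delta>0$, as $R\to\infty$,*
$$
E(y)-\sum_{j=1}^ME_j=-\sum_{j<j'}\frac{C_{jj'}}{|y_j-y_{j'}|^7}+O(R^{-8+\delta}),
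$$
*where*
$$
C_{jj'}=\frac{23(\alpha_j\alpha_{j'}+\beta_j\beta_{j'})-7(\alpha_j\beta_{j'}+\beta_j\alpha_{j'})}{(4\pi)^3}. \tag{1.3}
$$

This is the Feinberg–Sucher coefficient. It is strictly positive for identical atoms, since $\alpha_j>0$.

**Theorem 2.** *Conditions (E) and (D), and hence the conclusion of Theorem 1, hold in the following cases.*

(a) *$M$ hydrogen atoms with $g=0$, if $|\kappa|\le1$, $M\Lambda^3\le2$ and $M\alpha_{\rm f}\Lambda\le\frac14$. This includes two atoms with $\alpha_{\rm f}=1/137$ and any cutoff up to the electron rest energy.*

(b) *Any atoms whose Schrödinger Hamiltonians satisfy (E) and (D), if $\kappa(k)=\kappa_1(k/\alpha_{\rm f}^2)$ with $\kappa_1$ fixed and $\alpha_{\rm f}$ is small enough. This includes two helium atoms with $g=2$.*

For general atoms, (E) and (D) remain hypotheses, as in [AS]. Without them one expects forces of longer range, due to charges or permanent moments. Our error constant depends on $q,g,\kappa$ and the $Z_j$, and we do not describe the crossover from $R^{-6}$ to $R^{-7}$.

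The proof of Theorem 1 uses only that the pair potential is radial, infinitesimally form bounded, and equal to $1/(4\pi|x|)$ up to a rapidly decaying error. So it also covers the smeared Coulomb potential used in [MS1].

### Method

We split the field smoothly into hard and soft photons at a momentum $\sigma$ slightly larger than $1/R$. Up to an error smaller than any power of $1/R$, each atom can be given its own copy of the hard field (Section 3). A gauge transformation of the soft field then cancels the interatomic Coulomb energy (Section 4). A compactness argument, valid at every coupling, shows that each dressed atom has a gap of order $\sigma$, and that its reduced resolvent on dipole excitations is much smaller than $1/\sigma$ (Section 5). What remains is a perturbation problem whose small parameter is $\sigma$ rather than $q$ (Sections 6 and 7).

We use several known tools: the pull-through formula [Fr], photon partitions of unity [DG], the soft-photon and compactness arguments of [BFS, GLL], localization below the ionization threshold [G], and the Power–Zienau–Woolley transformation [PZ, W]. Gaps of the order of an infrared cutoff appear, at small coupling, in [BFP].

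## 2. Preliminaries

We shall meet variants $K$ of (1.1) with several independent photon fields, modified dispersion relations $\omega$, Dirichlet conditions, or an added bounded potential. Write $K[u,v]$ for the quadratic form and $K[u]=K[u,u]$. Let $X=(x_1,x_2,\dots)$ and $\langle X\rangle=(1+|X|^2)^{1/2}$. Let $T$ be the sum of $1$, $\sum p_i^2$ and the field energies. Put $Q=D(T^{1/2})$ and $\|u\|_Q=\|T^{1/2}u\|$.

The standard bound
$$\|\phi(f)u\|\le2\|(1+\omega^{-1/2})f\|\,\|(d\Gamma(\omega)+1)^{1/2}u\|$$
and the infinitesimal form boundedness of $V$ give
$$
C^{-1}\|u\|_Q^2\le K[u]+C\|u\|^2\le C'\|u\|_Q^2 . \tag{2.1}
$$
The constants are uniform in $R\ge1$ and in the auxiliary parameters below. If the coupling functions of $A$ and $B$ are changed by at most $\delta\le1$ in the norm $\sup_x\|(1+\omega^{-1/2})\,\cdot\,\|$, the new form $K'$ satisfies
$$
|K'[u]-K[u]|\le C\delta\|u\|_Q^2 . \tag{2.2}
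$$
For bounded real Lipschitz functions $\chi(X)$ we have the IMS formula
$$
K[\chi u]=\operatorname{Re}K[\chi^2u,u]+\tfrac12\big\||\nabla\chi|u\big\|^2 . \tag{2.3}
$$

**Lemma 3 (pull-through formula).** *Consider one of the fields in $K$, with coupling function $G_x$, number operator $\mathcal N$, and $\inf\omega>0$. Let $t\ge0$ and $u\in D(K)$, and suppose $f=(\bar K+t)u\in D(\mathcal N^{1/2})$. Then $\mathcal N^{1/2}u\in Q$, and for almost every $k$,*
$$
(\bar K+t+\omega(k))\,a(k)u=a(k)f-J(k)u,\qquad
J(k)=-q\sum_iG_{x_i}(k)\big(\pi_i+\tfrac{ig}2\,k\times s_i\big).
$$
*The sum runs over the electrons coupled to that field.*

*Proof.* Let $F=\min(\mathcal N+1,n)^{1/2}$. The commutators of $F$ with $\pi_i$ and $B(x_i)$ are bounded uniformly in $n$. Hence
$$
\bar K[Fu]\le\operatorname{Re}\bar K[F^2u,u]+C\|Fu\|_Q\|u\|_Q\le\|Fu\|\|Ff\|+C\|Fu\|_Q\|u\|_Q .
$$
Since $\inf\omega>0$, $\|Fu\|$ is bounded in $n$. By (2.1), so is $\|Fu\|_Q$. Thus $\mathcal N^{1/2}u\in Q$ and $a(\cdot)u\in L^2(dk;Q)$.

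If $\mathcal N^{1/2}v\in Q$, $v\in Q$ and $h$ is a test function, the commutation relations now give
$$
\bar K[a^*(h)v,u]=\bar K[v,a(h)u]+\int\overline{h(k)}\cdot\langle v,(\omega(k)a(k)+J(k))u\rangle\,dk .
$$
Such $v$ are dense in $Q$, so the formula follows. ∎

## 3. Separating the hard photons

Fix a sufficiently small $\varepsilon>0$. Let $L$ be a large parameter, assume $R\ge L$, and put
$$
\ell=L^\varepsilon,\qquad\sigma=\ell/L .
$$
All estimates are uniform in $y$. We write $O(L^{-\infty})$ for a quantity that is $O(L^{-n})$ for every $n$.

Choose smooth radial functions $\chi_{\rm s},\chi_{\rm h}\ge0$ with $\chi_{\rm s}^2+\chi_{\rm h}^2=1$, such that $\chi_{\rm s}=1$ for $|k|\le1$ and $\chi_{\rm s}=0$ for $|k|\ge2$. Replace the photon field by two independent fields, *soft* and *hard*, with cutoffs
$$
\kappa_{\rm s}(k)=\chi_{\rm s}(k/\sigma),\qquad\kappa_{\rm h}(k)=\kappa(k)\chi_{\rm h}(k/\sigma).
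$$
Since $\kappa_{\rm s}^2+\kappa_{\rm h}^2=\kappa^2$, a $k$-dependent rotation of $\mathfrak h\oplus\mathfrak h$ turns the new Hamiltonian into $H(y)\otimes1+1\otimes H_{\rm f}$.

The hard modes with $|k|<\sigma$ are uncoupled. Give the hard field the dispersion $\omega(k)=\sigma\omega_1(k/\sigma)$, where $\omega_1$ is smooth and radial, $\omega_1\ge\max(|k|,\frac12)$, and $\omega_1=|k|$ for $|k|\ge1$. Call the resulting operator $H'$.

Uncoupled modes can always be put in their vacuum. Therefore $\inf H'=E(y)$. For the same reason, $H'$ and $H(y)$ have the same infimum over states with any prescribed support in $X$.

We shall often estimate a Fourier transform at distances at least of order $L$, for a function that is smooth on the scale $\sigma$. Each integration by parts then gains a factor $(\sigma L)^{-1}=L^{-\varepsilon}$. In particular, in photon position space and for any fixed $c>0$,
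$$
\text{the coupling functions of }A_{\rm h}(x),B_{\rm h}(x)\text{ have norm }O(L^{-\infty})\text{ on }\{z:|z-x|\ge cL\}. \tag{3.1}
$$

Let $\mathsf d(X)=\min\max_i|x_i-y_{j(i)}|$, where the minimum is over assignments of exactly $Z_j$ electrons to each nucleus $j$. Let $H'_D$ be $H'$ with Dirichlet conditions on $\{\mathsf d<\ell\}$. The components of this set are permuted by relabelling the electrons. So $H_D'$ may be regarded as acting on
$$
\Big(\bigotimes_j\textstyle\bigwedge^{Z_j}L^2(\{|x-y_j|<\ell\};\mathbb C^2)\Big)\otimes\mathcal F_{\rm h}\otimes\mathcal F_{\rm s}.
$$
Define $\tilde H$ in the same way, but with $M$ independent hard fields, the $j$-th of which is coupled only to atom $j$.

**Proposition 4.** $E(y)=\inf\tilde H+O(L^{-\infty})$.

The proof uses two lemmas. Let $5\gamma>0$ be the smallest difference between the two sides of (E).

**Lemma 5.** (a) *There is $r_0$ such that $\bar H_j[u]\ge4\gamma\|u\|^2$ whenever $u=0$ for $|X|\le r_0$.*

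(b) *For large $L$, $H'[u]\ge(\sum E_j+2\gamma)\|u\|^2$ whenever $u=0$ on $\{\mathsf d<\ell/4\}$.*

*Proof.* Put $\varrho(x)=\min_j|x-y_j|$ and $b=L/(20(N+1))$. The shells $\{|\varrho-6nb|<3b\}$, $n=1,\dots,N+1$, are disjoint. In every configuration, one of them contains no electron.

Take a Lipschitz function $\chi:\mathbb R\to[0,1]$ that equals $0$ on $[-2,2]$ and $1$ outside $(-3,3)$. The functions $\prod_i\chi(\varrho(x_i)/b-6n)$ have squares summing to at least $1$. Normalizing them gives a symmetric quadratic partition of unity with gradients $O(1/L)$. By (2.3), at a cost $O(L^{-2})$, we may fix $n$ and assume that no electron has $|\varrho-6nb|<2b$.

The support of $u$ now splits into separated pieces, and the form is additive over them. On each piece, $n_j$ electrons lie within $(6n-2)b$ of $y_j$, and $n_0$ electrons have $\varrho\ge(6n+2)b$. Consider one piece.

Choose a smooth partition $\sum_{j=0}^M\eta_j^2=1$ of photon position space on the scale $b$. For $j\ge1$ let $\eta_j=1$ within $(6n-1)b$ of $y_j$, and let $\eta_0=1$ where $\varrho\ge(6n+1)b$. Then $\boldsymbol\eta f=(\eta_0f,\dots,\eta_Mf)$ is an isometry. So is $\Gamma(\boldsymbol\eta):\mathcal F_{\rm h}\to\mathcal F^{\otimes(M+1)}$, and
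$$\Gamma(\boldsymbol\eta)\phi(f)=\phi(\boldsymbol\eta f)\Gamma(\boldsymbol\eta).$$
We make the following comparisons.

* By (3.1), $\boldsymbol\eta$ places the coupling functions of an electron of cluster $j$ in the $j$-th component, up to $O(L^{-\infty})$.
* Since $\omega$ is uniformly Lipschitz, $\|[\omega,\eta_j]\|\le C\int|k||\hat\eta_j(k)|\,dk\le C/L$. Hence $\pm(\sum_j\eta_j\omega\eta_j-\omega)\le C\omega/\ell$.
* The Coulomb interaction between clusters is $O(1/L)$.
* By (2.2), dropping the soft field, lowering $\omega$ to $|k|$ and restoring the cutoff $\kappa$ cost at most $C\sigma^{1/2}\|u\|_Q^2$ in a lower bound.

Consequently
$$
H'[u]\ge H_{\rm cl}[\Gamma(\boldsymbol\eta)u]-o(1)\|u\|_Q^2,
$$
where $H_{\rm cl}$ is the sum of $M+1$ independent Hamiltonians of the form (1.1), one for each cluster. Unless $(n_j)=(0,Z_1,\dots,Z_M)$, (E) gives $H_{\rm cl}\ge\sum E_j+5\gamma$.

For a single atom and $u$ supported in $|X|\ge\sqrt{Z_j}\,L$, every piece has $n_0\ge1$. Fixing a large $L$ and using (2.1) proves (a).

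By (a) and (2.3), $\bar H_j\ge4\gamma\mathbf 1(|X|\ge\ell/4)-C\ell^{-2}$. On a neutral piece in (b), some electron is at distance at least $\ell/4$ from its nucleus. So the expectation of $H_{\rm cl}$ on such a piece is at least $\sum E_j+4\gamma-o(1)$. Together with (2.1), this proves (b). ∎

**Lemma 6.** $\inf H_D'=\inf\tilde H+O(L^{-\infty})$.

*Proof.* In this proof, modify $\omega$ smoothly on the uncoupled modes $|k|>\Lambda$, so that it equals $2\Lambda$ for $|k|\ge2\Lambda$ and remains at least $\sigma/2$. Neither infimum changes. Let $T_1$ be $T$ with the hard field energy replaced by the number of hard photons. Then $C^{-1}T\le T_1\le C\sigma^{-1}T$.

Let $U_j=\{z:|z-y_j|<L/4\}$. Let $\mathcal G$ be the space of states whose hard photons all lie in $\bigoplus_jL^2(U_j;\mathbb C^3)$. It is naturally a subspace of both Hilbert spaces: for $\tilde H$, the photons in $U_j$ belong to the $j$-th field.

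On $\mathcal G$ the two forms differ by $O(L^{-\infty})T_1$. Indeed, by (3.1) and (2.2) we may restrict the hard coupling functions of atom $j$ to $U_j$. After this, the only difference is the second quantization of $\sum_{j\ne j'}\mathbf 1_{U_j}\omega\mathbf 1_{U_{j'}}$. That operator has norm $O(L^{-\infty})$, because the convolution kernel of $\omega$ is bounded by $C_n\sigma^{1-n}|z|^{-n}$ for $z\neq0$ and every $n\ge1$.

It remains to show that each $K\in\{H_D',\tilde H\}$ has an almost minimizer in $\mathcal G$. Take a unit vector $u$ in the spectral subspace $\bar K\le e^{-L}$. For $K=H'_D$, Lemma 3 gives
$$
a(k)u=(\bar K+\omega(k))^{-1}a(k)\bar Ku-\sum_je^{-ik\cdot y_j}b_j(k),
$$
where $b_j$ collects the terms from the electrons of atom $j$.

The first term is $O(\sigma^{-3/2}e^{-L})$ in $L^2(dk;Q)$. The functions $b_j$ are smooth and supported in $\sigma\le|k|\le\Lambda$. Since $\omega\ge\sigma/2$ and $|x_i-y_j|\le\ell\le\sigma^{-1}$, their derivatives of order $n$ have $Q$-norm at most $C_n\sigma^{-n-3/2}$.

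Let $\mathsf P$ be the projection onto $\mathcal G$. It commutes with $T_1$, and $1-\mathsf P$ is bounded by the number of hard photons outside $\bigcup U_j$. Writing $\check a(z)$ for the annihilation operator in position space, Plancherel's theorem gives
$$
\|T_1^{1/2}(1-\mathsf P)u\|^2\le C\sigma^{-1}\int_{z\notin\bigcup U_j}\|\check a(z)u\|_Q^2\,dz=O(L^{-\infty}).
$$
For $K=\tilde H$, apply the same argument to each hard field. Only $b_j$ occurs for the $j$-th field. In both cases $\mathsf Pu$ has energy $\inf K+O(L^{-\infty})$ and serves as a trial state for the other operator. ∎

*Proof of Proposition 4.* Vectors in $Q$ with compact support in $X$ and bounded photon number form a form core $\mathcal C_j$ for $H_j$. Testing $\tilde H$ on products of such vectors with the soft vacuum gives $\inf\tilde H\le\sum E_j+o(1)$. Since $E(y)\le\inf H_D'$, Lemmas 5 and 6 show that $\bar H'\ge\gamma$ on states vanishing on $\{\mathsf d<\ell/4\}$.

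Let $\ell_n=(\frac12-2^{-n-1})\ell$ for $n\geq1$. Let $\chi_n$ be the function of $\mathsf d(X)$ that rises linearly from $0$ at $\ell_n$ to $1$ at $\ell_{n+1}$ and is constant elsewhere. For a unit vector $u$ in the spectral subspace $\bar H'\le e^{-L}$, (2.3) gives
$$
\gamma\|\chi_{n+1}u\|^2\le\bar H'[\chi_{n+1}u]\le e^{-L}+C_n\ell^{-2}\|\chi_nu\|^2 .
$$
By induction, $\|\chi_{n+1}u\|_Q=O(\ell^{-n})$. Thus $(1-\chi_{n+1})u$ is a trial state for $H_D'$ with energy $E(y)+O(\ell^{-n})$. Since $n$ is arbitrary, Lemma 6 completes the proof. ∎

## 4. Cancelling the Coulomb interaction

From now on, $x_i$ is measured from the nucleus of its atom, and the $j$-th hard field is translated accordingly. We write $i\in j$ for the electrons of atom $j$, and $\pi_i=p_i-qA_{\rm h}(x_i)$. We discard the uncoupled soft modes $|k|>2\sigma$ and denote the soft field energy by $H_{\rm s}$. Put
$$
c(k)=(2\pi)^{-3/2}\sqrt{|k|/2}\;\kappa_{\rm s}(k),\qquad
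\mathcal P_j(k)=q\sum_{i\in j}x_i\int_0^1e^{-i\tau k\cdot x_i}\,d\tau,
$$
$$
\Theta=q\sum_j\sum_{i\in j}\int_0^1x_i\cdot A_{\rm s}(y_j+\tau x_i)\,d\tau=\phi(\theta),\qquad
\theta(k)=\frac{c(k)}{|k|}P_k\sum_je^{-ik\cdot y_j}\mathcal P_j(k).
$$
The unitary $e^{i\Theta}$ preserves $Q$, because $X$ is bounded and $|k|^{-1/2}\theta$ and $|k|^{-1/2}\nabla_X\theta$ are square integrable. All components of $A_{\rm s}$ and $B_{\rm s}$ commute with each other. Differentiating $\Theta$ gives, for $i\in j$,
$$
e^{-i\Theta}\big(p_i-qA_{\rm s}(y_j+x_i)\big)e^{i\Theta}=p_i-q\mathcal A_i,\qquad
\mathcal A_i=\Big(\int_0^1\tau B_{\rm s}(y_j+\tau x_i)\,d\tau\Big)\times x_i .
$$
The field energy transforms as
$$
e^{-i\Theta}H_{\rm s}e^{i\Theta}=H_{\rm s}+\phi(i|k|\theta)+\big\||k|^{1/2}\theta\big\|^2 .
$$

Expand the last term in the atomic indices. The diagonal terms $S_j$ are $O(3)$-invariant potentials of a single atom, with $0\le S_j\le C\ell^2\sigma^3$.

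For the cross terms, note that $-ik\cdot\mathcal P_j=\hat\rho_j$, where $\hat\rho_j=q\sum_{i\in j}(e^{-ik\cdot x_i}-1)$ is the charge form factor of the neutral atom, nucleus included. The cross term for $j<j'$ is therefore
$$
\frac1{(2\pi)^3}\operatorname{Re}\int\kappa_{\rm s}^2\,e^{ik\cdot(y_j-y_{j'})}\Big(\overline{\mathcal P_j}\cdot\mathcal P_{j'}-\frac{\overline{\hat\rho_j}\,\hat\rho_{j'}}{|k|^2}\Big)dk .
$$
The Fourier transforms of $\kappa_{\rm s}^2$ and of $(1-\kappa_{\rm s}^2)|k|^{-2}$ are $O(L^{-\infty})$ at distances at least $L/2$. So this cross term equals *minus the Coulomb interaction between atoms $j$ and $j'$*, up to $O(L^{-\infty})$ uniformly in $X$.

Let $K_j$ be the Hamiltonian of atom $j$ in the ball of radius $\ell$, coupled to its hard field, with $S_j$ added. Proposition 4 now gives
$$
E(y)=\sum_j\inf K_j+\inf\mathbb H+O(L^{-\infty}),\qquad\mathbb H=H_0+W_1+W_2, \tag{4.1}
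$$
where
$$
H_0=\sum_j\bar K_j+H_{\rm s},\qquad W_2=\frac{q^2}2\sum_i\mathcal A_i^2,
$$
$$
W_1=\sum_jW_{1,j},\qquad W_{1,j}=\int\big(e^{-ik\cdot y_j}w_j(k)\cdot a^*(k)+{\rm h.c.}\big)dk .
$$
To write the kernels, let $v^\times$ be the matrix of $u\mapsto v\times u$, and put
$$
\lambda_x(k)=ic(k)\Big(\int_0^1\tau e^{-i\tau k\cdot x}d\tau\Big)\hat k^\times x^\times .
$$
Then $v\cdot\mathcal A_i=\phi(e^{-ik\cdot y_j}\lambda_{x_i}v)$ for $v\in\mathbb R^3$, and
$$
w_j(k)=ic(k)P_k\mathcal P_j(k)-q\sum_{i\in j}\Big(\lambda_{x_i}(k)\circ\pi_i+\tfrac{ig}2c(k)e^{-ik\cdot x_i}\,\hat k\times s_i\Big). \tag{4.2}
$$
Here $\circ$ means that the two operator orderings are averaged.

Formula (4.1) also holds for each atom alone, with the same $K_j$. Writing $\mathbb H^{(j)}$ for the one-atom version of $\mathbb H$, we obtain
$$
E(y)-\sum_jE_j=\inf\mathbb H-\sum_j\inf\mathbb H^{(j)}+O(L^{-\infty}). \tag{4.3}
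$$

If $g=0$, all these operators commute with the total spin of each atom. We then restrict each atom to the sector in which the third component of its spin is $0$ or $\frac12$, according to the parity of $Z_j$. This changes no infimum. By (D), we may thus assume in all cases that the ground state of $H_j$ is simple.

Rotations and the inversion commute with $K_j$. Here rotations act on positions and photons, and also on spins if $g\ne0$. Under these symmetries $d$ is a polar vector and $\mu$ is an axial vector.

## 5. A single dressed atom

Fix $j$ and write $K=K_j$ and $H=H_j$. Let $\Psi$ be the ground state of $H$. In this section $a(k)$ refers to the hard field, and no constant depends on $L$.

**Proposition 7.** *For large $L$ the following hold.*

(a) *$K$ has a simple normalized ground state $\psi$, and $\bar K\ge c\sigma$ on $\psi^\perp$ for some $c>0$.*

(b) *If $Y$ is a component of $d$ or $\mu$, then $Y\psi\perp\psi$ and $\|\bar K^{-1}Y\psi\|\le C\sqrt{\log L}$.*

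(c) *Define $\alpha_j(L),\beta_j(L)$ by (1.2) with $K,\psi$ in place of $H_j,\Psi$. These numbers converge to $\alpha_j,\beta_j$, which are finite.*

*Proof.* **Step 1: comparison with $H$.** Extension by zero embeds the form domain of $K$ in that of $H$. By (2.2) and $\omega\ge|k|$, we have $H[u]\le K[u]+o(1)\|u\|_Q^2$. Also $K[v]\to H[v]$ for $v\in\mathcal C_j$. Hence $\inf K\to E_j$, and
$$
\bar H[u]\le(1+o(1))\bar K[u]+o(1)\|u\|^2,\qquad\bar K[v]\to\bar H[v]\quad(v\in\mathcal C_j). \tag{5.1}
$$
By Lemma 5(a), $\bar K\ge\gamma$ on states vanishing for $|X|\le r_0$.

**Step 2: electron localization.** Let $t\ge0$, $u\in D(K)$ and $f=(\bar K+t)u$. We claim that
$$
\|\langle X\rangle^nu\|_Q\le C_n\big(\|u\|+\|\langle X\rangle^nf\|\big). \tag{5.2}
$$
For $n=0$ this follows from (2.1). Otherwise, choose a smooth radial $\chi$ that vanishes for $|X|\le r_0$ and equals $\langle X\rangle^n$ for large $|X|$. Then $|\nabla\chi|^2\le\gamma\chi^2+C_n$, and (2.3) gives
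$$
\gamma\|\chi u\|^2\le\bar K[\chi u]\le\|\chi u\|\|\chi f\|+\tfrac\gamma2\|\chi u\|^2+C_n\|u\|^2 .
$$
This bounds first $\|\chi u\|$ and then $\|\chi u\|_Q$, which proves (5.2).

**Step 3: photon bounds.** Assume also that $f\in D(\mathcal N^{1/2})$. Define
$$
\zeta_t^2=1+\int_{\sigma\le|k|\le\Lambda}\frac{dk}{|k|(t+|k|)^2}\le C\log\Big(2+\frac1{t+\sigma}\Big),
$$
$$
\|f\|_t=\zeta_t\|\langle X\rangle f\|+\Big(\int\frac{\|a(k)f\|^2}{(t+\omega(k))^2}\,dk\Big)^{1/2}.
$$
In Lemma 3, write $J(k)=-qG_0(k)\sum_i\pi_i+J'(k)$. Since $|e^{-ik\cdot x}-1|\le|k||x|$,
$$
\|J'(k)u\|+|k|\,\|\nabla_kJ'(k)u\|\le C|k|^{1/2}\|\langle X\rangle u\|_Q .
$$
The identity $i[K,d]=q\sum\pi_i$ gives $q\sum\pi_iu=i(\bar K+t)du-i\,df$. With $\mathcal R_k=(\bar K+t+\omega(k))^{-1}$, Lemma 3 therefore yields $a(k)u=b(k)+r(k)$, where
$$
b(k)=iG_0(k)\mathcal R_k(\bar K+t)du-\mathcal R_kJ'(k)u,\qquad
r(k)=\mathcal R_k\big(a(k)f-iG_0(k)\,df\big).
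$$
The function $b$ is supported in $\sigma\le|k|\le\Lambda$. Using (5.2) and $\|\mathcal R_k(\bar K+t)\|\le1$, we get
$$
\|b(k)\|+|k|\,\|\nabla b(k)\|\le C|k|^{-1/2}(\|u\|+\|f\|_t),\qquad\|r\|_{L^2(dk)}\le C\|f\|_t . \tag{5.3}
$$
In particular,
$$
\|\mathcal N^{1/2}u\|\le C(\|u\|+\|f\|_t). \tag{5.4}
$$

**Step 4: compactness.** *Suppose that $L_n\to\infty$, $t_n\ge0$, $\|u_n\|=1$, and $f_n=(\bar K+t_n)u_n$ satisfies $\|f_n\|_{t_n}\to0$, where $K$ is taken at $L=L_n$. Then a subsequence of $u_n$ converges in norm to a multiple of $\Psi$.*

By (5.4), precompactness will follow once each fixed photon-number component of $u_n$ is precompact. By (5.2), these components are tight in $X$ and equicontinuous in $L^2$ under translations of $X$. By (5.3), the functions $k\mapsto a(k)u_n$ have the same two properties in $k$. Indeed, $r_n\to0$ in $L^2$, while the $b_n$ have a common square-integrable majorant and are uniformly Lipschitz away from $0$.

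By Bose symmetry, the same holds in every photon variable. The Kolmogorov–Riesz theorem now gives precompactness. Finally, $\bar K[u_n]\le\|f_n\|\to0$. By (5.1) and lower semicontinuity, every limit is a ground state of $H$.

**Step 5: the gap.** If (a) fails, there are $L_n\to\infty$ such that the projections $\Pi=\mathbf 1(\bar K\le\sigma/n)$ have rank at least two.

The norms $\|\langle X\rangle\Pi\|$ and $\|\mathcal N^{1/2}\Pi\|$ are finite, because $X$ is bounded and $\omega\ge\sigma/2$. For a unit vector $u\in\operatorname{Ran}\Pi$, the vector $f=\bar Ku$ lies in $\operatorname{Ran}\Pi$ and has norm at most $\sigma/n$. So (5.2) gives
$$\|\langle X\rangle\Pi\|\le C\big(1+\tfrac\sigma n\|\langle X\rangle\Pi\|\big),$$
and hence $\|\langle X\rangle\Pi\|\le C$. It follows that
$$
\|f\|_0\le C\zeta_0\sigma/n+(2/n)\|\mathcal N^{1/2}\Pi\| .
$$
Insert this in (5.4) and take the supremum over $u$. For large $n$ we get $\|\mathcal N^{1/2}\Pi\|\le C$, and therefore $\|f\|_0\le C/n$.

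Since the rank is at least two, we can choose $u=u_n\perp\Psi$. This contradicts Step 4 and proves (a). Step 4 with $f_n=0$ also shows that $\psi\to\Psi$, after a choice of phases.

**Step 6: the reduced resolvent.** Rotation invariance gives $Y\psi\perp\psi$. By (5.3), $\|a(k)\psi\|\le C|k|^{-1/2}$. Applying (5.2) to the equation $(\bar K+\omega)a(k)\psi=-J(k)\psi$ improves this to
$$\|\langle X\rangle a(k)\psi\|_Q\le C|k|^{-1/2}.$$
Also $\|[a(k),Y]\psi\|\le C|k|^{-1/2}$. Thus $\|a(k)Y\psi\|\le C|k|^{-1/2}$, with support in $\sigma\le|k|\le\Lambda$. Together with (5.2), this gives $\|Y\psi\|_t\le C\zeta_t$.

We claim that, for large $L$ and all $t\ge0$,
$$
\|(\bar K+t)^{-1}Y\psi\|\le C\zeta_t . \tag{5.5}
$$
If not, normalizing the vectors on the left produces a sequence that satisfies the hypotheses of Step 4. Its terms are orthogonal to $\psi$, and $\psi\to\Psi$, which is a contradiction. Taking $t=0$ proves (b).

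**Step 7: the polarizabilities.** By (5.1), $\psi\to\Psi$ in the form norm of $H$. The uniform bound (5.2) with $n=2$ then gives $Y\psi\to Y\Psi$, where on the right $Y$ is the moment defined with the cutoff $\kappa$.

For a strictly positive operator $F$ we have $\langle f,F^{-1}f\rangle=\sup_v(2\operatorname{Re}\langle f,v\rangle-F[v])$. So the two statements in (5.1) imply, for each $t>0$,
$$
\langle Y\psi,(\bar K+t)^{-1}Y\psi\rangle\to\langle Y\Psi,(\bar H+t)^{-1}Y\Psi\rangle .
$$
Let $\nu$ be the spectral measure of $\bar K$ in $Y\psi$. By (5.5), $\nu([0,t])\le Ct^2\log(2+1/t)$. Therefore $\int s^{-3/2}d\nu(s)\le C$, and
$$
0\le\int\Big(\frac1s-\frac1{s+t}\Big)d\nu(s)\le C\sqrt t
$$
uniformly in $L$. Letting first $L\to\infty$ and then $t\downarrow0$ proves (c). The last term in $\beta_j$ converges by (5.2). ∎

## 6. The soft photons

In this section and the next, $a(k)$ refers to the soft field. We write $u\lesssim v$, or $u=O_*(v)$, if $|u|\le C\ell^pv$ for an absolute exponent $p$. Because $\varepsilon$ is small, the errors $O_*(\sigma^s)$, $s>0$, occurring below tend to zero.

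### Bounds on the coupling

Let $w^\#$ denote a component of $w$ or its adjoint. Expanding the exponentials in (4.2) gives
$$
w_j(k)=ic(k)\big(P_kd-\hat k\times\mu\big)+w_j'(k),\qquad
\lambda_x(k)=\tfrac i2c(k)\,\hat k^\times x^\times+O_*(|k|^{3/2}), \tag{6.1}
$$
with
$$\|w_j^\#(k)v\|\lesssim|k|^{1/2}\|v\|_Q,\qquad\|w_j'^\#(k)v\|\lesssim|k|^{3/2}\|v\|_Q.$$

The vector $\langle\psi_j,w_j(k)\psi_j\rangle\in\mathbb C^3$ is orthogonal to $k$ and invariant under rotations about $k$. So it vanishes. Apply Proposition 7(b) to the leading term of $w_j$ and Proposition 7(a) to $w_j'$. Since $|k|\le2\sigma$, we obtain
$$
w_j^\#(k)\psi_j\perp\psi_j,\qquad\|\bar K_j^{-1}w_j^\#(k)\psi_j\|_Q\lesssim|k|^{1/2}. \tag{6.2}
$$

### Removing the lowest modes

Put $m=\sigma^{8/3}$, and let $\mathbb H_m$ be $\mathbb H$ with the modes $|k|<m$ deleted. With or without these modes, the Cauchy–Schwarz inequality gives
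$$
|W_1[u]|\lesssim\sigma^{3/2}\|H_0^{1/2}u\|\,\|(H_0+1)^{1/2}u\|\lesssim\sigma^{1/6}(H_0+m)[u]. \tag{6.3}
$$
We claim that
$$
\inf\mathbb H=\inf\mathbb H_m+O_*(\sigma^8). \tag{6.4}
$$
For the upper bound, put the low modes in their vacuum. This costs $O_*(m^4)$.

For the lower bound, drop the nonnegative part of $W_2$ that is quadratic in the low modes. Then
$$
\mathbb H[u]\ge\mathbb H_m[u]+\int_{|k|<m}\Big(|k|\,\|a(k)u\|^2+2\operatorname{Re}\langle a(k)u,\tilde w(k)u\rangle\Big)dk,
$$
where
$$\tilde w=\sum_je^{-ik\cdot y_j}\Big(w_j+q^2\sum_{i\in j}\lambda_{x_i}\mathcal A_i^{\ge m}\Big)$$
and $\mathcal A_i^{\ge m}$ contains only the retained modes. By (6.3) and $W_2\geq0$, $\|\tilde w(k)u\|^2\lesssim|k|\,(\mathbb H_m+1)[u]$. Completing the square, the integral is at least $-O_*(m^3)(\mathbb H_m+1)[u]$. Since $m^3=\sigma^8$, this proves (6.4).

From now on, all soft momenta satisfy $m\le|k|\le2\sigma$.

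### Expanding the energy

The operator $H_0$ has the simple ground state $\Phi_0=\bigotimes_j\psi_j\otimes\Omega$, where $\Omega$ is the soft vacuum, and its gap is at least $m$.

For $S\subset\{1,\dots,M\}$, let $\Pi_S$ project each atom $j\in S$ onto $\psi_j^\perp$ and every other atom onto its ground state. These projections commute with $H_0$, and $H_0\ge c\sigma$ on $\operatorname{Ran}(1-\Pi_\emptyset)$. For vectors $v$ with at most two soft photons,
$$
\|W_1v\|\lesssim\sigma^2\|(H_0+1)^{1/2}v\|,\qquad
\|\Pi_\emptyset W_1v\|\lesssim\sigma^2\|H_0^{1/2}v\|,\qquad
\|W_2v\|\lesssim\sigma^4\|v\|. \tag{6.5}
$$
These bounds follow from (6.1), (6.2) and $\int_{|k|\le2\sigma}|k|\,dk=C\sigma^4$.

Define
$$
\Phi_1=-H_0^{-1}W_1\Phi_0,\qquad \mathsf e=\langle\Phi_0,W_1\Phi_1+W_2\Phi_0\rangle,
$$
$$
\xi=W_1\Phi_1+(W_2-\mathsf e)\Phi_0,\qquad\Phi_2=-H_0^{-1}\xi .
$$
Both inverses act on vectors orthogonal to $\Phi_0$.

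**Lemma 8.** $\ \inf\mathbb H_m=\mathsf e-\langle\xi,H_0^{-1}\xi\rangle+O_*(\sigma^8)$.

*Proof.* By (6.2), $\|(H_0+1)^{1/2}\Phi_1\|\lesssim\sigma^2$. By (6.5), $|\mathsf e|+\|\xi\|\lesssim\sigma^4$.

The vector $\Pi_\emptyset\xi$ has exactly two photons:
$$
\Pi_\emptyset\xi=\frac12\sum_j\sum_{\nu,\nu'}\iint e^{-i(k+k')\cdot y_j}\,\mathcal T_j(k,k')_{\nu\nu'}\,a_\nu^*(k)a_{\nu'}^*(k')\,\Phi_0\,dk\,dk' .
$$
Omitting the index $j$, its kernel is
$$
\begin{aligned}
\mathcal T(k,k')_{\nu\nu'}={}&-\langle w_\nu(k)^*\psi,(\bar K+|k'|)^{-1}w_{\nu'}(k')\psi\rangle
-\langle w_{\nu'}(k')^*\psi,(\bar K+|k|)^{-1}w_\nu(k)\psi\rangle\\
&+q^2\sum_i\big\langle\psi,\big(\lambda_{x_i}(k)\lambda_{x_i}(k')^{\mathsf T}\big)_{\nu\nu'}\psi\big\rangle .
\end{aligned} \tag{6.6}
$$
By (6.2), $|\mathcal T|\lesssim\sqrt{|k||k'|}$. Hence $\|H_0^{-1}\Pi_\emptyset\xi\|\lesssim\sigma^3$. The atomic gap gives the same bound for $(1-\Pi_\emptyset)\xi$. Thus
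$$
\|\Phi_2\|\lesssim\sigma^3,\qquad\|H_0^{1/2}\Phi_2\|^2=\langle\xi,H_0^{-1}\xi\rangle\lesssim\sigma^7 .
$$

Let $\Phi=\Phi_0+\Phi_1+\Phi_2$, so that $\|\Phi\|^2=1+O_*(\sigma^4)$. By construction,
$$
r:=(\mathbb H_m-\mathsf e)\Phi=W_1\Phi_2+(W_2-\mathsf e)(\Phi_1+\Phi_2).
$$
By (6.5), $\|r\|\lesssim\sigma^5$ and $\|\Pi_\emptyset r\|\lesssim\sigma^{11/2}$. Therefore
$$
\langle r,(H_0+m)^{-1}r\rangle\lesssim\sigma^9+\sigma^{11}/m\lesssim\sigma^8 . \tag{6.7}
$$
The operator $W_1$ changes the parity of the soft photon number, and $W_2$ preserves it. Hence
$$
\langle\Phi,r\rangle=\langle\xi,\Phi_2\rangle+(W_2-\mathsf e)[\Phi_1]+(W_2-\mathsf e)[\Phi_2]=-\langle\xi,H_0^{-1}\xi\rangle+O_*(\sigma^8).
$$
Using $\Phi$ as a trial state gives the upper bound.

For the lower bound, write a unit vector as $u=z\Phi+v$ with $z=\langle\Phi_0,u\rangle$. Then $|z|\le1$ and $v\perp\Phi_0$. Use the gap of $H_0$, (6.3), $W_2\ge0$ and $\mathsf e=o(m)$. They give $(\mathbb H_m-\mathsf e)[v]\ge\frac14(H_0+m)[v]$. Consequently
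$$
\begin{aligned}
(\mathbb H_m-\mathsf e)[u]&\ge|z|^2\langle\Phi,r\rangle-2|\langle v,r\rangle|+\tfrac14(H_0+m)[v]\\
&\ge|z|^2\langle\Phi,r\rangle-4\langle r,(H_0+m)^{-1}r\rangle .
\end{aligned}
$$
Since $\langle\xi,H_0^{-1}\xi\rangle\ge0$, (6.7) finishes the proof. ∎

### Subtracting the one-atom energies

Let $\Phi_{1,j}$, $\mathsf e_j$ and $\xi_j$ be the corresponding objects for atom $j$ alone, with the other atoms in their ground states. By (6.2), $\Phi_{1,j}\in\operatorname{Ran}\Pi_{\{j\}}$, and $W_{1,j'}\Phi_{1,j}\in\operatorname{Ran}\Pi_{\{j,j'\}}$ for $j'\ne j$. It follows that
$$
\mathsf e=\sum_j\mathsf e_j,\qquad\xi=\sum_j\xi_j+\sum_{j\ne j'}W_{1,j'}\Phi_{1,j},\qquad\xi_j\in\operatorname{Ran}(\Pi_\emptyset+\Pi_{\{j\}}).
$$
Since $H_0\ge\bar K_{j'}$ and these operators commute, (6.2) gives
$$\|H_0^{-1/2}W_{1,j'}\Phi_{1,j}\|\lesssim\sigma^2\|\Phi_{1,j}\|\lesssim\sigma^4.$$
So the components of $\xi$ with two excited atoms contribute $O_*(\sigma^8)$ in Lemma 8. The components with one excited atom cancel exactly in (4.3). Only the cross terms in $\Pi_\emptyset\xi$ remain:
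$$
E(y)-\sum_jE_j=-\sum_{j<j'}\operatorname{Re}\iint\frac{e^{i(k+k')\cdot(y_j-y_{j'})}}{|k|+|k'|}\operatorname{tr}\big(\mathcal T_j^*\mathcal T_{j'}\big)(k,k')\,dk\,dk'+O_*(\sigma^8). \tag{6.8}
$$

## 7. Proof of Theorem 1

In (6.6), replace both resolvents by $\bar K^{-1}$. By the resolvent identity and (6.2), the error is $O_*(\sigma^2)$. Next replace $w$ and $\lambda$ by their leading terms in (6.1). This also costs $O_*(\sigma^2)$, as one sees by letting $\bar K^{-1}$ act on the factor that is not being replaced.

Rotation and inversion symmetry give
$$
2\langle d_\nu\psi,\bar K^{-1}d_{\nu'}\psi\rangle=\alpha_j(L)\delta_{\nu\nu'},\qquad\langle d_\nu\psi,\bar K^{-1}\mu_{\nu'}\psi\rangle=0 .
$$
The corresponding $\mu\mu$ matrix is also a multiple of the identity, and the expectation of $x_i^\times(x_i^\times)^{\mathsf T}$ equals that of $\frac23|x_i|^2$. Therefore
$$
\mathcal T_j(k,k')=c(k)c(k')\Big(\alpha_j(L)P_kP_{k'}+\beta_j(L)\,\hat k^\times(\hat k'^\times)^{\mathsf T}\Big)+O_*(\sigma^2). \tag{7.1}
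$$
The remainder contributes $O_*(\sigma^8)$ to (6.8). In the leading term we may restore the momenta below $m$, at a cost $O(m^4\sigma^3)$.

In the trace in (6.8), the products $\alpha\alpha$ and $\beta\beta$ carry the factor $\operatorname{tr}(P_kP_{k'})$. The mixed products carry the factor $2\hat k\cdot\hat k'$. Put $z=y_j-y_{j'}$ and write $(|k|+|k'|)^{-1}=\int_0^\infty e^{-t(|k|+|k'|)}dt$. With the polarizabilities evaluated at $L$, the integral becomes
$$
(\alpha_j\alpha_{j'}+\beta_j\beta_{j'})\int_0^\infty\operatorname{tr}D_t^2\,dt+(\alpha_j\beta_{j'}+\beta_j\alpha_{j'})\int_0^\infty2F_t\cdot F_t\,dt,
$$
where the dot product is bilinear and
$$
D_t=\int c(k)^2e^{ik\cdot z-t|k|}P_k\,dk,\qquad F_t=\int c(k)^2e^{ik\cdot z-t|k|}\,\hat k\,dk .
$$

Replacing $\kappa_{\rm s}$ by $1$ changes $D_t$ and $F_t$ by at most $C_n\sigma^4(\sigma|z|)^{-n}e^{-\sigma t/2}$, for every $n\ge5$. This follows from $n$ integrations by parts. Without the cutoff, we use
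$$
\int\frac{e^{ik\cdot z-t|k|}}{(2\pi)^3\,2|k|}\,dk=\frac1{4\pi^2(t^2+|z|^2)} .
$$
Applying $\nabla\otimes\nabla-\Delta$ and $i\partial_t\nabla$ to this identity gives
$$
D_t=\frac{(t^2-|z|^2)\mathbf 1+2\,z\otimes z}{\pi^2(t^2+|z|^2)^3},\qquad F_t=\frac{2it\,z}{\pi^2(t^2+|z|^2)^3}.
$$
So the cutoff affects the time integrals only by $O(L^{-\infty})$, and without it
$$
\operatorname{tr}D_t^2=\frac{3(t^2+|z|^2)^2-8t^2|z|^2}{\pi^4(t^2+|z|^2)^6},\qquad2F_t\cdot F_t=-\frac{8t^2|z|^2}{\pi^4(t^2+|z|^2)^6}.
$$
Since $\int_0^\infty(1+t^2)^{-4}dt=5\pi/32$ and $\int_0^\infty t^2(1+t^2)^{-6}dt=7\pi/512$, the two time integrals are
$$
\frac{23}{64\pi^3|z|^7}\qquad\text{and}\qquad-\frac7{64\pi^3|z|^7}.
$$

Let $C_{jj'}(L)$ be (1.3) evaluated at $\alpha_j(L),\beta_j(L)$. Given $\delta\in(0,1)$, choose $\varepsilon$ so small that $O_*(\sigma^8)=O(L^{-8+\delta})$. We have proved that, uniformly for $R\ge L$,
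$$
E(y)-\sum_jE_j=-\sum_{j<j'}\frac{C_{jj'}(L)}{|y_j-y_{j'}|^7}+O(L^{-8+\delta}). \tag{7.2}
$$

Proposition 7(c) gives $C_{jj'}(L)\to C_{jj'}$, and (7.2) itself supplies a rate. Conditions (E) and (D) pass to each pair of atoms. Apply (7.2) to the pair $j,j'$ at distance $2L$, once with parameter $L$ and once with parameter $2L$. The left sides agree, so
$$
|C_{jj'}(L)-C_{jj'}(2L)|\le CL^{-1+\delta}.
$$
Summing over $L,2L,4L,\dots$ gives $|C_{jj'}(L)-C_{jj'}|\le CL^{-1+\delta}$. Taking $L=R$ in (7.2) proves Theorem 1. ∎

## 8. Proof of Theorem 2

Let $\mathcal E(Z,n)$ be the lowest Schrödinger energy of $n$ electrons and a nucleus of atomic number $Z$, in Hartree units. We first show that
$$
\mathcal E(Z,n)\ge-\tfrac5{16}Z^2n\qquad(n\ge Z+1). \tag{8.1}
$$
Let $h_i=\frac12p_i^2-Z/|x_i|$. For $Z=1$, let $\varphi$ be the ground state of $h_1+h_2$, so that $h_1+h_2\ge-\frac58-\frac38|\varphi\rangle\langle\varphi|$. We have $\langle\varphi,|x_1-x_2|\varphi\rangle\le\sqrt6<\frac83$. The Cauchy–Schwarz inequality therefore gives the projection bound $|x_1-x_2|^{-1}\ge\frac38|\varphi\rangle\langle\varphi|$, as in Bazley's method.

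By scaling, $h_1+h_2+Z|x_1-x_2|^{-1}\ge-\frac58Z^2$ for every $Z$. Summing over pairs and dividing by $n-1\ge Z$ proves (8.1).

**(a)** The ground state of the spinless one-electron Pauli–Fierz Hamiltonian with Coulomb potential is unique at every coupling [Hi, HH]. This gives (D).

To check (E), write $A(x)=b+b^*$, where $b$ is the annihilation part. For a unit vector $u$, put $h=H_{\rm f}[u]$. The three vectors $|k|^{-1/2}G_xe_\nu$ are orthogonal and have equal norms. Hence
$$
\|b^*u\|^2=\|bu\|^2+c_0,\qquad\|bu\|^2\le c_1h,\qquad c_0\le\frac{\Lambda^2}{4\pi^2},\quad c_1\le\frac{\Lambda}{6\pi^2}.
$$
It follows that $\|Au\|^2\ge(\|b^*u\|-\|bu\|)^2\ge c_0-2\sqrt{c_0c_1h}$. Since $\operatorname{div}A=0$,
$$
\begin{aligned}
\tfrac12\|(p-qA)u\|^2&=\tfrac12\|pu\|^2-2q\operatorname{Re}\langle pu,bu\rangle+\tfrac{q^2}2\|Au\|^2\\
&\ge\tfrac38\|pu\|^2+\tfrac12q^2c_0-8q^2c_1h-q^2\sqrt{c_0c_1h}.
\end{aligned}
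$$
Sum over $n\le M$ electrons and add $H_{\rm f}$. The hypotheses give $8nq^2c_1\le4/(3\pi)<\frac12$, and
$$
\tfrac12h-nq^2\sqrt{c_0c_1h}\ \ge\ -\frac{n^2\alpha_{\rm f}^2\Lambda^3}{3\pi^2}\ >\ -\frac{n\alpha_{\rm f}^2}{12}.
$$
By (8.1) and scaling, $\frac38\sum p_i^2+V\ge-\frac5{12}n\alpha_{\rm f}^2$ for one proton and $n\ge2$ electrons. The same bound is trivial with no nucleus and $n\ge1$. In both cases the energy exceeds $\frac n2(q^2c_0-\alpha_{\rm f}^2)$.

Testing with the hydrogen ground state and the photon vacuum gives $E_1\le\frac12(q^2c_0-\alpha_{\rm f}^2)$. Thus $E_1(n)>nE_1$ for $2\le n\le M$, and $E_0(n)>nE_1$ for $1\le n\le M$. These inequalities imply (E).

**(b)** We use the weak-coupling argument of [BFS]. Rescale electron positions by $\alpha_{\rm f}^{-1}$, and photon momenta and energies by $\alpha_{\rm f}^2$. The Hamiltonian becomes the Schrödinger operator plus $H_{\rm f}$, with coupling functions of size $O(\alpha_{\rm f}^{3/2})$. By (2.2), the energies in (E) converge to their Schrödinger values, so (E) holds for small $\alpha_{\rm f}$. The same comparison shows that the bound of Lemma 5(a) holds with $\gamma$ and $r_0$ independent of $\alpha_{\rm f}$.

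Let $u$ be a normalized ground state of $H_j$. Steps 2 and 3 of Section 5 apply to $u$ with $t=0$ and $f=0$: truncate the weight in Step 2, and apply Lemma 3 to the modes $|k|>\delta$ for each $\delta>0$. They give $\|a(k)u\|\le C\alpha_{\rm f}^{3/2}|k|^{-1/2}$ on the support of $\kappa_1$, and $a(k)u=0$ elsewhere.

Thus, uniformly in $u$, the photon number tends to zero and the Schrödinger energy tends to its isolated minimum. For small $\alpha_{\rm f}$, the projection onto the Schrödinger ground states tensored with the vacuum is therefore injective on the ground states of $H_j$. This projection commutes with spin rotations, so (D) follows.

Finally, consider two Schrödinger helium atoms. The helium ground state is a non-degenerate singlet, by the Perron–Frobenius theorem. We have $\mathcal E(2,1)=-2$, and Hylleraas's variational bound [Hy] gives $\mathcal E(2,2)<-2.9$. By (8.1), $\mathcal E(2,3)\ge-3.75$ and $\mathcal E(2,4)\ge-5$. Free electrons have lowest energy $0$. Hence every other distribution of the four electrons has energy greater than $2\mathcal E(2,2)$, which is (E). ∎
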